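\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\rn}{\rr^N}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bp}{\bar{p}}
\newcommand{\al}{\alpha}
\newcommand{\gm}{\gamma}
\newcommand{\kp}{\kappa}
\newcommand{\lm}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\sig}{\sigma}
\newcommand{\z}{\zeta}
\newcommand{\Wp}{W^{1,\mathbf{p}}}
\newcommand{\Wo}{W_o^{1,\mathbf{p}}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\loc}{\operatorname{loc}}

\begin{document}
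\title[Wiener Criterion for the Anisotropic $p$-Laplacian]
{The Wiener Criterion and Pointwise Potential Estimates for
Anisotropic $p$-Laplacian Type Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anisotropic $p$-Laplacian, Wiener criterion, Wolff potential,
boundary regularity}
\subjclass[2020]{Primary 35J70, 35J92, 31C45; Secondary 35B65}
\begin{abstract}
A necessary and sufficient condition of Wiener type is established for the
regularity of a boundary point, relative to the anisotropic $p$-Laplacian and
to a class of quasilinear equations modelled on it. Non-negative
super-solutions are estimated pointwise, from above and below, by an
anisotropic Wolff potential. Both results hold when the harmonic mean $\bp$ of
the exponents is at most $N$ and $\max p_i<(N-1)\bp/(N-\bp)$. The criterion is
shown to fail for all exponents above this threshold.
\end{abstract}
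\maketitle

\section{Introduction}
Let $E$ be a bounded open subset of $\rn$, $N\ge2$, and consider the Dirichlet
problem
\begin{equation}\label{eq:D}
\dvg\bA(x,Du)=0\ \text{ weakly in }E,\qquad u-g\in\Wo(E).
\end{equation}
The field $\bA:\rn\times\rn\to\rn$ is measurable in $x$ and continuous in
$\xi$. For given exponents $1<p_1\le\dots\le p_N$ and a given $\Lambda\ge1$, it
satisfies
\begin{equation}\label{eq:str}
\begin{gathered}
\bA(x,\xi)\cdot\xi\ge\Lambda^{-1}\Phi(\xi),\qquad
|A_i(x,\xi)|\le\Lambda\Phi(\xi)^{1-\frac1{p_i}},\\
\big(\bA(x,\xi)-\bA(x,\xi')\big)\cdot(\xi-\xi')>0\quad\text{for }\xi\ne\xi',
\end{gathered}
\end{equation}
where $\Phi(\xi)=\sum_i|\xi_i|^{p_i}$. The model is the anisotropic
$p$-Laplace equation
\begin{equation}\label{eq:proto}
\sum_{i=1}^N\big(|u_{x_i}|^{p_i-2}u_{x_i}\big)_{x_i}=0.
\end{equation}
The space $\Wp(E)$ consists of the $u\in L^1(E)$ with $u_{x_i}\in L^{p_i}(E)$
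for all $i$, and $\Wo(E)$ is the closure of $C_o^\infty(E)$ in it. Infima,
suprema and limits of measurable functions are meant in the essential sense.
A point $x_o\in\partial E$ is \emph{regular} if for every
$g\in\Wp(\rn)\cap C(\rn)$ the solution of \eqref{eq:D} tends to $g(x_o)$ as
$x\to x_o$ within $E$.

Set
\[
\sig=\sum_{i=1}^N\frac1{p_i}=\frac N{\bp},\qquad \kp=\frac{\sig-1}{N-1}.
\]
Unless otherwise stated, we assume $0\le\kp<1/p_N$, that is,
\begin{equation}\label{eq:range}
\bp\le N\qquad\text{and}\qquad p_N<\frac{(N-1)\bp}{N-\bp},
\end{equation}
the last quotient being infinite if $\bp=N$. The intrinsic boxes of the
equation are
\[
tQ_\rho=\prod_{i=1}^N\big(-t\rho^{1/p_i},\,t\rho^{1/p_i}\big),\qquad t,\rho>0.
\]
We call $t$ the \emph{height} of the box, and write $K=Q_1=(-1,1)^N$. For a
compact subset $S$ of a bounded open set $U$, let
\[
\cp(S;U)=\inf\Big\{\int_U\Phi(D\vp)\,dx:\ \vp\in C_o^\infty(U),\
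\vp=1\text{ near }S\Big\}.
\]
For other subsets of $U$ take the supremum over their compact subsets. Having
fixed $x_o\in\partial E$, write $\cp S=\cp(S;x_o+2K)$, and for $0<\rho\le1$
define
\begin{equation}\label{eq:delta}
\delta(\rho)=\sup\Big\{t\in(0,1]:\
\cp\big((x_o+tQ_\rho)\setminus E\big)>t^{N-1}\rho^{\sig-1}\Big\},
\end{equation}
with $\sup\emptyset=0$. The Wiener condition at $x_o$ is
\begin{equation}\label{eq:W}
\int_0^1\delta(\rho)\,\frac{d\rho}\rho=\infty.
\end{equation}

Lower bounds for solutions will be proved under either of two hypotheses.
\begin{itemize}
\item[(H1)] There is a continuous odd field $\bB(\xi)$, independent of $x$ and
satisfying \eqref{eq:str}, such that
\[
|A_i(x,\xi)-B_i(\xi)|\le\eps_o\Phi(\xi)^{1-\frac1{p_i}}
\]
for all $i$ and $\xi$, and for a.e.\ $x$ in the set under consideration.
Moreover, for each $\eps>0$ there is $C_\eps$ such that, for all $\xi,\xi'$,
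\begin{equation}\label{eq:um}
\Phi(\xi-\xi')\le\eps\big(\Phi(\xi)+\Phi(\xi')\big)
+C_\eps\big(\bB(\xi)-\bB(\xi')\big)\cdot(\xi-\xi').
\end{equation}
\item[(H2)] $p_N-p_1\le1/q$, with no further condition on $\bA$.
\end{itemize}
By the \emph{data} we mean $N$, the $p_i$, $\Lambda$ and, under (H1), the
numbers $C_\eps$. The letter $\gm$ stands for constants that depend on the data
alone, unless another dependence is indicated. The number $\eps_o>0$ depends on
the data, and $q>1$ depends only on $N$, $\Lambda$ and $p_1$. Both are fixed in
Section~\ref{S:pos}.

\begin{theorem}\label{T:W}
Let \eqref{eq:str} and \eqref{eq:range} hold. Then \eqref{eq:W} holds at every
regular point $x_o\in\partial E$. If in addition {\rm(H1)} holds near $x_o$, or
{\rm(H2)} holds, then $x_o$ is regular if and only if \eqref{eq:W} holds. In
particular, \eqref{eq:W} characterizes the regular points for
\eqref{eq:proto}.
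\end{theorem}

Call $u$ \emph{superharmonic} in an open set if it is bounded below and finite
a.e., its truncations $\min\{u,k\}$ are local weak super-solutions, and
$\bA(x,Du)$ is locally integrable. Here $Du$ is defined through the
truncations. Then $\mu=-\dvg\bA(x,Du)$ is a non-negative Radon measure, the
\emph{measure of} $u$. Pointwise values are given by
$u(x)=\liminf_{y\to x}u(y)$; this changes $u$ only on a null set
(Remark~\ref{R:lsc}). Introduce the potential
\begin{equation}\label{eq:pot}
\begin{aligned}
w_\mu(x,\rho)&=\sup\big\{t>0:\ \mu(x+tQ_\rho)>t^{N-1}\rho^{\sig-1}\big\},\\
\bW_\mu(x,R)&=\int_0^Rw_\mu(x,\rho)\,\frac{d\rho}\rho.
\end{aligned}
\end{equation}

\begin{theorem}\label{T:P}
Let \eqref{eq:str} and \eqref{eq:range} hold. There are constants $\gm,L>1$,
depending only on the data, with the following property. Let $h,R>0$, and let
$u\ge0$ be superharmonic in $x_o+LhQ_R$, where {\rm(H1)} or {\rm(H2)} holds.
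Let $\mu_o$ be the restriction of its measure $\mu$ to $x_o+hQ_R$. If
$\inf_{x_o+hQ_R}u\le h$, then
\begin{equation}\label{eq:loc}
\gm^{-1}\bW_{\mu_o}(x_o,R)\le u(x_o)\le\gm\big[h+\bW_{\mu_o}(x_o,R)\big].
\end{equation}
If {\rm(H1)} or {\rm(H2)} holds in $\rn$, and $u$ is superharmonic in $\rn$
with $\inf u=0$, then
\begin{equation}\label{eq:glob}
\gm^{-1}\bW_\mu(x,\infty)\le u(x)\le\gm\bW_\mu(x,\infty)
\qquad\text{for all }x\in\rn.
\end{equation}
\end{theorem}

The threshold in \eqref{eq:range} cannot be raised.

\begin{theorem}\label{T:S}
Let $\bp<N$ and $p_N>(N-1)\bp/(N-\bp)$. Then there are a bounded open set $E$
and a point $x_o\in\partial E$ which satisfies \eqref{eq:W} and is not regular
for \eqref{eq:proto}.
\end{theorem}

The criterion identifies the exponents for which all Lipschitz domains are
regular. Let $I=\{i:p_i>p_1\}$ and $\sig_I=\sum_{i\in I}1/p_i$.

\begin{corollary}\label{C:cone}
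Let \eqref{eq:str} and \eqref{eq:range} hold, and let $x_o=0\in\partial E$.
\begin{itemize}
\item[(i)] If $\sig_I\le1$ and $E$ satisfies an exterior cone condition at
$x_o$, then \eqref{eq:W} holds. Hence $x_o$ is regular under {\rm(H1)} or
{\rm(H2)}.
\item[(ii)] Let $\sig_I>1$ and $1\le a<\min_{i\in I}p_i/p_1$. If near $x_o$ the
complement of $E$ lies in $\{|x|^a\le Cx_1\}$ for some $C>0$, then $x_o$ is
not regular.
\end{itemize}
\end{corollary}

\begin{remark}
The second inequality in \eqref{eq:range} is automatic if $N=2$, if $N=3$ and
$p_1\ge2$, or if $p_2=\dots=p_N$. If $\bp>N$, then $\Wo(E)$ embeds in
$L^\infty(E)$ (\cite{Tr}). In that case $u-g$ is a uniform limit of functions
in $C_o^\infty(E)$, and every boundary point is regular.
\end{remark}

\begin{remark}
By compactness, \eqref{eq:um} holds for every continuous, strictly monotone
field with the homogeneity of \eqref{eq:proto}. Thus (H1) holds near $x_o$ for
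$A_i=a_i(x)|\xi_i|^{p_i-2}\xi_i$, if the measurable coefficients
$\Lambda^{-1}\le a_i\le\Lambda$ are continuous at the single point $x_o$. In
general $\bB$ need not be differentiable, homogeneous or variational, and
$\Lambda$ may be arbitrarily large.
\end{remark}

\begin{remark}\label{R:H}
For $\mu=0$, \eqref{eq:glob} says that entire solutions bounded below are
constant. Likewise, let $u\ge0$ be a solution in $x_o+3LhQ_R$, under (H1) or
(H2). Applying \eqref{eq:loc} with height $2h$ at each point of $x_o+hQ_R$
gives the intrinsic Harnack inequality
\[
\inf_{x_o+hQ_R}u\le h\quad\Longrightarrow\quad\sup_{x_o+hQ_R}u\le2\gm h.
\]
If $\bp<N$ and $\mu$ is the unit mass at the origin, the potential in
\eqref{eq:glob} equals $\kp^{-1}\min_i|x_i|^{-\kp p_i/(1-\kp p_i)}$.
\end{remark}

\begin{remark}
We do not decide whether Theorem~\ref{T:W} persists when
$p_N=(N-1)\bp/(N-\bp)$, and we make no claim on the sufficiency of
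\eqref{eq:W} when both (H1) and (H2) fail. Under (H1) some constants come from
a compactness argument and are not explicit.
\end{remark}

\section{Novelty and Significance}
Regular points were characterized by Wiener \cite{W} for the Laplacian, and by
Littman, Stampacchia and Weinberger \cite{LSW} for linear equations with
measurable coefficients. For isotropic equations of $p$-Laplacian type,
sufficiency is due to Maz'ya \cite{Ma} and to Gariepy and Ziemer \cite{GZ}.
Necessity is due to Lindqvist and Martio \cite{LM} for $p>N-1$, and to
Kilpel\"ainen and Mal\'y \cite{KM2} in general. The two-sided estimate by the
Wolff potential is in \cite{KM1,KM2}. There are extensions to Orlicz and
generalized Orlicz growth \cite{BKh,CGZ,LL}, where the growth is still the same
in all directions. A criterion for the parabolic $p$-Laplacian was recently
given by Avelin and Parviainen \cite{AP}.

For anisotropic equations, the theory has been mainly an interior one. Our
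starting point is the paper of DiBenedetto, Gianazza and Vespri \cite{DGV},
where bounded solutions of equations with measurable coefficients are proved to
be locally H\"older continuous under a condition of the form (H2). Bounded
solutions of \eqref{eq:proto} with $p_1\ge2$ are locally Lipschitz \cite{BB}.
The threshold in \eqref{eq:range} occurs in the existence theory with measure
data \cite{BGM}, and in the upper bounds of C\^{\i}rstea and V\'etois \cite{CV}
for fundamental solutions. For $\bp=N$, the iteration of \cite{KM2} is adapted
in \cite{SSY} to obtain interior continuity in the presence of an $L^1$ term.

A Harnack inequality for \eqref{eq:proto} was proved in \cite{CMV} for
$2<p_i<\bp(1+1/N)$. Byun and Kim \cite{BK} extended it to the whole range
\eqref{eq:range} with $p_1\ge2$, by means of an explicit barrier. For
$p_1\ge2$ they also constructed non-constant, non-negative entire solutions
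when $\kp p_N\ge1$; so \eqref{eq:glob} fails for such exponents, the endpoint
included. Remark~\ref{R:H} extends their inequality for \eqref{eq:proto} to
$p_1>1$ and to the fields in (H1).

To our knowledge, neither a characterization of regular points nor a two-sided
potential estimate for general measures was available for unequal exponents
with $\bp<N$, even for \eqref{eq:proto}. Corollary~\ref{C:cone} shows that the
interior stability found in \cite{DGV} does not extend to the boundary. If
$N=3$ and $p_1<p_2=p_3<2$, the vertex of a conical hole about the $x_1$-axis is
irregular, however close the exponents are. If $N=7$ and
$\mathbf p=(2,5,\dots,5)$, even a spherical shell has irregular points.

Three features of the argument seem to be new. The first is the form of
\eqref{eq:delta} and \eqref{eq:pot}. We prescribe the size $1/\rho$ of
$\Phi(Du)$, and let the measure select the box. The result is the classical
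criterion when the $p_i$ are equal. Otherwise it also records where the
complement of $E$ lies within $x_o+Q_\rho$ (Section~\ref{S:ex}). The second is
that under \eqref{eq:range} the selected boxes are nested. This allows the
levels in the iteration for the upper bound to be prescribed in advance, in
terms of $\mu$. The third is the expansion of positivity under (H1), which uses
no explicit barrier: we show that a limiting set of positivity is invariant
under all translations.

The test function in Lemma~\ref{L:step}, and the passage from potential
estimates to a Wiener test, come from \cite{KM1,KM2}. An intrinsic potential
for parabolic equations appears in \cite{LSS}. Lemma~\ref{L:weak} is an
estimate of the type in \cite{BGM,CV}. Comparison with translates of a
non-explicit solution is an idea of \cite{CMV}. Lemma~\ref{L:DG} and
Section~\ref{S:H2} follow \cite{DG,DGV}.

\section{Preliminaries and Intrinsic Geometry}
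Write $\cE(f)=\int\Phi(Df)\,dx$, and $[f>k]$ for the set where $f>k$. In the
next lemma the dimension $N\ge1$ and the exponents $p_i>1$ are arbitrary.

\begin{lemma}\label{L:LS}
Let $U$ be bounded and open, and let $f\in\Wo(U)$. If $0\le k<l$ and
$|[f\ge l]|>0$, then
\begin{equation}\label{eq:LS}
(l-k)^N|[f\ge l]|^{N-1}\le
\Big(\int_{[k<f<l]}\Phi(Df)\,dx\Big)^\sig|[f>k]|^{N-\sig}.
\end{equation}
Let $V_o=|[f\ge\frac12]|$ and $V_1=|[f\ge1]|>0$. If $V_o\le e^JV_1$ for an
integer $J\ge1$, then
\begin{equation}\label{eq:log}
\cE(f)^\sig\ge\gm^{-1}J^{\sig-N}V^{\sig-1}\qquad
\text{for some }V\in[V_1,V_o].
\end{equation}
\end{lemma}
\begin{proof}
Apply the Gagliardo--Nirenberg inequality
$\|v\|_{N/(N-1)}^N\le\prod_i\|v_{x_i}\|_1$ to $v=\min\{(f-k)_+,l-k\}$, and
H\"older's inequality to each factor. This gives \eqref{eq:LS}.

Divide $[\frac12,1]$ into $J$ equal intervals $[k,l]$. The non-negative numbers
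\[
\frac1{\cE(f)}\int_{[k<f<l]}\Phi(Df)\,dx+\frac1J\ln\frac{|[f\ge k]|}{|[f\ge l]|}
\]
add up to at most $2$, so one of them is at most $2/J$. For that interval, with
$V=|[f\ge l]|$, inequality \eqref{eq:LS} gives
$(2J)^{-N}V^{N-1}\le(2\cE(f)/J)^\sig(e^2V)^{N-\sig}$.
\end{proof}

For $\sig>1$, Troisi's inequality
$\|f\|^N_{N/(\sig-1)}\le\gm\prod_i\|f_{x_i}\|_{p_i}$ (\cite{Tr}) implies
\begin{equation}\label{eq:Tr}
|[f\ge\tfrac12]|\le\gm\,\cE(f)^{\frac\sig{\sig-1}}.
\end{equation}
From now on $x_o=0$. A standard cutoff function shows that a box $S\subset K$
with half-edges $\ell_i$ satisfies
\begin{equation}\label{eq:box}
\cp S\le\gm\Big(\prod_i\ell_i\Big)\sum_i\ell_i^{-p_i}.
\end{equation}
Since $\sig\ge1$, the cutoff functions of the boxes $Q_\rho$, $\rho\le1$, have
bounded energy. The average of $J$ of them, with disjointly supported
gradients, has energy at most $\gm J^{1-p_1}$. Hence
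\begin{equation}\label{eq:point}
\cp\overline Q_\rho\to0\qquad\text{as }\rho\to0.
\end{equation}

\subsection{Scaling and the Potential}
Given $h,R>0$, let $(Ty)_i=hR^{1/p_i}y_i$ and $\tilde u(y)=u(Ty)/h$. If
$-\dvg\bA(x,Du)=\mu$, then $-\dvg\tilde\bA(y,D\tilde u)=\tilde\mu$, where
\begin{equation}\label{eq:scale}
\tilde A_i(y,\xi)=R^{1-\frac1{p_i}}A_i\big(Ty,(R^{-1/p_j}\xi_j)_j\big),\qquad
\tilde\mu(S)=\frac{\mu(TS)}{h^{N-1}R^{\sig-1}}.
\end{equation}
This transformation preserves \eqref{eq:str} and (H1), with the same constants.
So does the passage from $\bA(x,\xi)$ to $-\bA(x,-\xi)$. Every statement on $K$
therefore has a version on $hQ_R$. In that version, values of $u$ are measured
in units of $h$, and masses in units of $h^{N-1}R^{\sig-1}$. Note that
$\bW_\mu(0,R)=h\bW_{\tilde\mu}(0,1)$.

Definition \eqref{eq:pot} makes sense for any bounded, non-negative, monotone
set function $\lm$ in place of $\mu$. We omit the argument $x=0$. Put
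\[
P_\rho=\rho^{-\kp}Q_\rho,\qquad b=\frac1{p_N}-\kp>0.
\]
The box $\tau P_\rho$ has height $\tau\rho^{-\kp}$, and its unit of mass is
$\tau^{N-1}$. By \eqref{eq:range}, boxes with the same unit of mass are nested:
\begin{equation}\label{eq:nest}
P_{\theta\rho}\subset\theta^bP_\rho\qquad\text{for }0<\theta\le1.
\end{equation}
Therefore the function
\[
\tau_\lm(\rho)=\rho^\kp w_\lm(\rho)
=\sup\{\tau>0:\lm(\tau P_\rho)>\tau^{N-1}\}
\]
is non-decreasing. It is bounded by $\lm(\rn)^{1/(N-1)}$. By monotonicity, for
every $\theta\in(0,1)$,
\begin{equation}\label{eq:sum}
\frac1{\gm(\theta)}\sum_{j\ge1}w_\lm(\theta^jR)\le\bW_\lm(R)
\le\gm(\theta)\sum_{j\ge0}w_\lm(\theta^jR).
\end{equation}

\begin{lemma}\label{L:pot}
{\rm(i)} If $M\ge1$ and $C^{b(N-1)}=M$, then
$w_{M\lm}(\rho)\le Cw_\lm(C\rho)$. In particular, the finiteness of
$\bW_{c\lm}(R)$ does not depend on $c,R\in(0,\infty)$.

{\rm(ii)} Given $L_o>1$ and $R>0$, there is a possibly finite or empty sequence
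of boxes $\cQ_j=t_jQ_{\rho_j}\subset\lm(\rn)^{1/(N-1)}P_R$ such that
\[
\lm(\cQ_j)>t_j^{N-1}\rho_j^{\sig-1},\qquad L_o\cQ_{j+1}\subset\cQ_j,\qquad
\bW_\lm(R)\le\gm(L_o)\sum_jt_j.
\]
\end{lemma}
\begin{proof}
(i) Let $M\lm(\tau P_\rho)>\tau^{N-1}$, and put $\tau'=C^{-b}\tau$. By
\eqref{eq:nest}, $\tau P_\rho\subset\tau'P_{C\rho}$, so that
$\lm(\tau'P_{C\rho})>(\tau')^{N-1}$. Thus
$\tau_{M\lm}(\rho)\le C^b\tau_\lm(C\rho)$, and the claim follows since
$b+\kp<1$.

(ii) Let $2L_o\theta^b=1$ and $\rho_j=\theta^jR$. As long as
$\tau_\lm(\rho_j)>0$, choose $\tau_j>\frac12\tau_\lm(\rho_j)$ with
$\lm(\tau_jP_{\rho_j})>\tau_j^{N-1}$, and set $\cQ_j=\tau_jP_{\rho_j}$. Then
$\tau_{j+1}\le\tau_\lm(\rho_j)<2\tau_j$. Now use \eqref{eq:nest} and
\eqref{eq:sum}.
\end{proof}

\subsection{Energy Inequalities and Comparison Functions}
The following facts are proved as in the isotropic case \cite{HKM}, by
truncation and weak compactness. Let $U,U'$ be bounded open sets.
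\begin{itemize}
\item If $f\in\Wp(U)$ and $0\le f\le v\in\Wo(U)$, then $f\in\Wo(U)$.
\item The minimum of non-negative elements of $\Wo(U)$ and $\Wo(U')$ is in
$\Wo(U\cap U')$.
\item Lipschitz functions vanishing outside $U$ are in $\Wo(U)$. So are their
$L^1$ limits along sequences of bounded energy.
\end{itemize}
By the Browder--Minty theorem, the Dirichlet problem in $U$ is uniquely
solvable, also with a right-hand side in the dual of $\Wo(U)$. Strict
monotonicity gives the comparison principle: if $u,v\in\Wp(U)$,
$-\dvg\bA(x,Dv)\le-\dvg\bA(x,Du)$ in $U$, and $(v-u)_+\in\Wo(U)$, then
$v\le u$.

If $u$ is a super-solution, so is $\min\{u,k\}$. If $u$ is superharmonic, the
fluxes of its truncations converge to $\bA(x,Du)$ in $L^1_{\loc}$. Hence their
measures converge weakly to the measure of $u$.

Let $u$ be a bounded super-solution in $U$, with measure $\mu$. Let
$0\le\z\le1$ be Lipschitz with compact support in $U$, and put $m=p_N$. By
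mollification,
\begin{equation}\label{eq:test}
0\le\int\bA(x,Du)\cdot D\vp\,dx\le\int\z\,d\mu
\qquad\text{if }\vp\in\Wp(U),\ 0\le\vp\le\z.
\end{equation}
Testing with $(k-u)_+\z^m$ and using Young's inequality gives
\begin{equation}\label{eq:cacc}
\int_{[u<k]}\Phi(Du)\z^m\,dx\le\gm\int\Phi\big((k-u)_+D\z\big)\,dx.
\end{equation}
Testing with $\z^{m+1}$ gives
$\int\z^{m+1}d\mu\le\gm\int\z^m\big(\Phi(Du)+\Phi(D\z)\big)dx$. Combining this
with \eqref{eq:cacc} for $k=1$, we get
\begin{equation}\label{eq:mucap}
\mu(S)\le\gm\cp(S;U)\qquad\text{for compact }S\subset U,\ \text{ if }0\le u\le1.
\end{equation}

\begin{lemma}\label{L:red}
Let $u\in\Wp(U)$ be a bounded, non-negative super-solution in $U$, and let
$S\subset U$ be compact. Take $\z\in C_o^\infty(U)$ with $0\le\z\le1$ and
$\z=1$ near $S$. Let $v\in u\z+\Wo(U\setminus S)$ solve the equation in
$U\setminus S$. Then $0\le v\le u$, $v=u$ a.e.\ on $S$, and $v\in\Wo(U)$ is a
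super-solution in $U$ whose measure is carried by $S$.
\end{lemma}
\begin{proof}
Both $v_-$ and $(v-u)_+$ are dominated by $|v-u\z|$, so $0\le v\le u$ by
comparison. Let $0\le\vp\in C_o^\infty(U)$ and $\psi=\min\{1,(u-v)/\eps\}$.
Since $\eps\vp\psi\le\vp u(1-\z)+\vp|v-u\z|$, we have
$\vp\psi\in\Wo(U\setminus S)$. Test the equation for $v$ with $\vp\psi$, test
the inequality for $u$ with $\vp(1-\psi)$, and add. This gives
\begin{multline*}
\int\big[\psi\bA(x,Dv)+(1-\psi)\bA(x,Du)\big]\cdot D\vp\,dx\\
\ge\int\vp\big[\bA(x,Du)-\bA(x,Dv)\big]\cdot D\psi\,dx\ge0.
\end{multline*}
Let $\eps\to0$, and recall that $Du=Dv$ a.e.\ on $[u=v]$.
\end{proof}

When $u\equiv h\in(0,1]$, we call $v$ the \emph{potential of $S$ in $U$ of
height $h$}. It does not depend on $\z$. Its measure satisfies
$h\mu(S)=\int\bA(x,Dv)\cdot Dv\,dx$, and hence
\begin{equation}\label{eq:capmu}
\Lambda h\,\mu(S)\ge\cE(v)\ge h^{p_N}\cp(S;U).
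\end{equation}

\section{DeGiorgi Type Lemmas}\label{S:DG}
Only \eqref{eq:str} and \eqref{eq:range} are used in this section. The
constants can be chosen in terms of $N$, $\Lambda$, $p_1$, an upper bound for
$p_N$, and a positive lower bound for $1-\kp p_N$. Set
\[
\al=\frac{1-\kp p_N}4,\qquad r=(1+\al)(p_N-1),\qquad
s=(1+r)(1-\kp)-\frac{\al\sig}{N-1}.
\]
Since $\kp(p_N-1)<1$ and $1\le\sig<N$, we have
\begin{equation}\label{eq:rs}
p_N-1<r\le s-\al,\qquad (1+s)(1-\kp)-s\ge\frac\al N.
\end{equation}

\begin{lemma}\label{L:DG}
There is $\nu_o>0$ such that, if $u\ge0$ is superharmonic in $2K$ and
$|[u<1]\cap2K|\le\nu_o$, then $u\ge\frac12$ in $K$.
\end{lemma}
\begin{proof}
Let $k_n=\frac12+2^{-n-1}$, $K_n=(1+2^{-n})K$ and $Y_n=|[u<k_n]\cap K_n|$. Take
a cutoff function $\z$ in $K_n$, equal to $1$ on $K_{n+1}$, with
$|D\z|\le\gm2^n$. By \eqref{eq:cacc}, $f=(k_n-u)_+\z^m$ satisfies
$\cE(f)\le\gm2^{nm}Y_n$. Inequality \eqref{eq:LS}, with the levels $0$ and
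$2^{-n-2}$, yields $Y_{n+1}\le\gm^{n+1}Y_n^{N/(N-1)}$. Thus $Y_n\to0$ if $Y_0$
is small enough.
\end{proof}

\begin{remark}\label{R:lsc}
At a.e.\ point $x$, a superharmonic $u$ is approximately continuous with
respect to the boxes $x+Q_\rho$. At such a point let $l=\liminf_{y\to x}u(y)$,
and suppose $2t=u(x)-l>0$. Apply Lemma~\ref{L:DG} on $x+tQ_\rho$ to
$u-\inf_{x+2tQ_\rho}u$. For small $\rho$ it gives $u\ge l+t/4$ near $x$, which
is absurd. Hence $l=u(x)$.
\end{remark}

\begin{lemma}\label{L:weak}
Let $0\le v\in\Wo(U)$ be a super-solution in $U$, with $\mu(U)\le M$. Then
\[
\int_{[v<k]}\Phi(Dv)\,dx\le\Lambda Mk\ \text{ for }k>0,\qquad
|[v\ge k]|\le\gm(M,|U|)\,k^{-s}\ \text{ for }k\ge1.
\]
\end{lemma}
\begin{proof}
For the first inequality, test with $\min\{v,k\}$, approximated by compactly
supported Lipschitz functions with values in $[0,k]$. Put $V(k)=|[v\ge k]|$.
By \eqref{eq:LS} with $l=2k$, we have $V(2k)\le\gm(M)(V(k)/k)^{1-\kp}$. By
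\eqref{eq:rs}, the numbers $a_j=\max\{1,2^{js}V(2^j)\}$ satisfy
$a_{j+1}\le\max\{1,\gm(M)2^{-j\al/N}\}a_j$. Hence they are bounded.
\end{proof}

\begin{lemma}\label{L:mass}
There is $\nu\in(0,1)$ such that, if $u\ge0$ is superharmonic in $3K$ and
$\mu(K)>1$, then $|[u\ge\nu]\cap2K|\ge\nu$.
\end{lemma}
\begin{proof}
Since $K$ is open, the hypothesis holds for some truncation of $u$. So we may
assume that $u$ is bounded. Let $\mu'$ be the restriction of $\mu/\mu(K)$ to
$K$. Since $0\le\mu'\le\mu$, it belongs to the dual of $\Wo(2K)$. Let
$v\in\Wo(2K)$ solve $-\dvg\bA(x,Dv)=\mu'$. By comparison $0\le v\le u$, and
Lemma~\ref{L:weak} applies to $v$ with $M=1$. A test function equal to $1$ on
$K$ gives
\[
1\le\gm\sum_i\int_{2K}\Phi(Dv)^{1-\frac1{p_i}}\,dx.
\]
The part of the $i$-th integral over a set $G\subset[v<k]$ is at most
$(\Lambda k)^{1-1/p_i}|G|^{1/p_i}$. For $H\ge1$, split $2K$ into the sets
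$[v<\nu]$, $[\nu\le v<H]$ and $[2^jH\le v<2^{j+1}H]$, $j\ge0$. Since $s>p_N-1$,
we obtain
\[
1\le\gm\sum_i\Big(\nu^{1-\frac1{p_i}}+H\,|[v\ge\nu]|^{\frac1{p_i}}
+H^{\frac{p_i-1-s}{p_i}}\Big).
\]
Fix $H$ so that the last terms contribute at most $\frac12$. For small $\nu$,
the inequality is then incompatible with $|[v\ge\nu]|<\nu$.
\end{proof}

\begin{lemma}\label{L:step}
If $u$ is superharmonic in $K$, then
\[
\int_{\frac12K\cap[u>1]}u^r\,dx\le
\gm\Big(\int_{K\cap[u>0]}(1+u)^r\,dx+\mu(K)\Big)^{\frac N{N-1}}.
\]
\end{lemma}
\begin{proof}
Fix a cutoff function $\z\in C_o^\infty(K)$, equal to $1$ on $\frac12K$, and
set
\[
Z=\int_{K\cap[u>0]}(1+u)^r\,dx+\int\z\,d\mu.
\]
We bound the left-hand side by $\gm Z^{N/(N-1)}$. This bound passes from the
truncations of $u$ to $u$, so we may assume that $u$ is bounded. Take
$\vp=[1-(1+u_+)^{-\al}]\z^m$ in \eqref{eq:test}. On $[u>0]$, Young's inequality
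gives
\[
\Phi(Du)^{1-\frac1{p_i}}\z^{m-1}\le
\eps\frac{\Phi(Du)\z^m}{(1+u)^{1+\al}}+\gm(\eps)(1+u)^{(1+\al)(p_i-1)}.
\]
It follows that
\[
\int_{[u>0]}\frac{\Phi(Du)\z^m}{(1+u)^{1+\al}}\,dx\le\gm Z.
\]
For $k\ge\frac12$ let $f=\min\{(u-k)_+,k\}\z^m$. Then $|[f>0]|\le k^{-r}Z$, and
\[
\cE(f)\le\gm\big(k^{1+\al}+k^{p_N-r}\big)Z\le\gm k^{1+\al}Z.
\]
By \eqref{eq:LS} with the levels $0$ and $k$, and by the definition of $s$,
\[
|[u\ge2k]\cap\tfrac12K|\le\gm k^{-s}Z^{\frac N{N-1}}.
\]
Since $s>r$, summing over dyadic values of $k$ proves the lemma.
\end{proof}

\begin{proposition}\label{P:up}
Let $u\ge0$ be superharmonic in $K$, and extend its measure by zero outside
$K$. Assume that $\mu(K)\le M$, and that $|[u\ge k]\cap K|\le Mk^{-s}$ for all
$k\ge1$. Then
\[
u(0)\le\gm(M)\big[1+\bW_\mu(1)\big].
\]
\end{proposition}
\begin{proof}
Let $\eps\in(0,1)$ be a number to be chosen in terms of the data. Set
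$\lm=\mu/\eps$, and let $C$ be the constant of Lemma~\ref{L:pot}(i) for the
factor $1/\eps$. Put $\tau_0=2(M/\eps)^{1/(N-1)}$, and fix $\rho_0\le1/C$ so
small that $\tau_0P_{\rho_0}\subset K$. With $\theta^b=\frac12$, define
\[
\rho_j=\theta^j\rho_0,\qquad t_0=\tau_0\rho_0^{-\kp},\qquad
t_{j+1}=\max\big\{\tfrac12t_j,\,2w_\lm(\rho_{j+1})\big\},\qquad
\cQ_j=t_jQ_{\rho_j}.
\]
The positive numbers $\tau_j=t_j\rho_j^\kp$ satisfy
$\tau_j\ge2\tau_\lm(\rho_j)$ for all $j\ge0$. Since $\tau_\lm$ is
non-decreasing and $\kp\ge0$, it follows that $\tau_{j+1}\le\tau_j$. Therefore
\begin{equation}\label{eq:Qj}
\cQ_{j+1}\subset\tfrac12\cQ_j,\qquad
|\cQ_j|\le2^N\theta^{-\sig}|\cQ_{j+1}|,\qquad
\mu(\cQ_j)\le\eps\,t_j^{N-1}\rho_j^{\sig-1}.
\end{equation}
For $l_0\ge1$ to be chosen, let $l_{j+1}=l_j+t_j$ and
\[
Y_j=\frac1{|\cQ_j|}\int_{\cQ_j\cap[u>l_j]}\Big(1+\frac{u-l_j}{t_j}\Big)^rdx.
\]
On $[u>l_{j+1}]$ we have $1+(u-l_{j+1})/t_{j+1}\le2(u-l_j)/t_j$. Apply
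Lemma~\ref{L:step} to $u-l_j$ on $\cQ_j$. By \eqref{eq:Qj},
\[
Y_{j+1}\le\gm_1(Y_j+\eps)^{\frac N{N-1}},
\]
where $\gm_1$ is independent of $\eps$ and $M$. Choose $\eps$ so that
$\gm_1(2\eps)^{N/(N-1)}\le\eps$. By hypothesis $Y_0\le\gm(M)l_0^{r-s}$, so we
can choose $l_0$, depending on $M$ and the data, with $Y_0\le\eps$.

By induction $Y_j\le\eps<1$ for all $j$. Hence $u\le l_j$ on a subset of
$\cQ_j$ of positive measure. The boxes $\cQ_j$ shrink to the origin, and so
\[
u(0)\le l_0+\sum_{j\ge0}t_j\le l_0+2t_0+4\sum_{j\ge1}w_\lm(\rho_j).
\]
By Lemma~\ref{L:pot}(i) and \eqref{eq:sum}, the last sum is at most
$\gm\bW_\mu(1)$.
\end{proof}

\section{Expansion of Positivity}\label{S:pos}
\begin{proposition}\label{P:pos}
The numbers $\eps_o$ and $q$ can be fixed, along with $L_o\ge4$ and
$\eta\in(0,1)$ depending only on the data, so that the following holds. Let
$u\ge0$ be superharmonic in $L_oK$, where {\rm(H1)} or {\rm(H2)} holds. If
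$\mu(K)>1$, then $u\ge\eta$ in $K$.
\end{proposition}

By Lemma~\ref{L:mass} and truncation, it suffices to prove $u\ge\eta$ in $K$
for super-solutions in $L_oK$ such that
\begin{equation}\label{eq:meas}
0\le u\le1,\qquad|[u\ge\nu]\cap2K|\ge\nu.
\end{equation}

\subsection{Proof under (H1)}
Suppose the claim is false. Then for each $n\ge4$ there are fields
$\bA_n,\bB_n$, with the given data, satisfying (H1) in $nK$ with $\eps_o=1/n$.
There are also super-solutions $u_n$ for $\bA_n$ in $nK$, satisfying
\eqref{eq:meas} and
\begin{equation}\label{eq:contra}
\inf_Ku_n<\frac1n.
\end{equation}
By \eqref{eq:cacc} their energies are locally bounded. Along a subsequence,
$u_n\to u$ in $L^1_{\loc}(\rn)$ and a.e., and $u\not\equiv0$.

\smallskip\noindent\emph{Step 1. Sets of positivity.}
Let $f$ be the a.e.\ limit, in some open set, of super-solutions
$0\le f_n\le1$ for fields satisfying \eqref{eq:str}. Denote by $\Omega(f)$ the
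open set of points near which $f$ is bounded away from zero.

Suppose $[f>c]$ has density one at $x$, for some $c>0$. Choose $\tau<c$ so that
\[
|[f\le c]\cap(x+2\tau K)|<\nu_o\tau^N.
\]
For large $n$ the same bound holds with $[f_n<\tau]$ in place of $[f\le c]$.
Lemma~\ref{L:DG} then gives $f_n\ge\tau/2$ in $x+\tau K$. Thus $\Omega(f)$
contains almost all of $[f>0]$. Moreover, on each compact subset of
$\Omega(f)$, the $f_n$ with $n$ large have a common positive lower bound.

In particular $\Omega=\Omega(u)$ is not empty. To contradict
\eqref{eq:contra}, it is enough to prove that $\Omega=\rn$.

\smallskip\noindent\emph{Step 2. Barriers.}
For large integers $j$ let $\cQ_j=j^{-b/2}P_j$, and let $t_j$ be its height.
All half-edges of $\cQ_j$ lie between $j^{b/2}$ and $j$. Let $v_{j,n}$ be the
potential of $\overline K$ in $3\cQ_j$, of height $1$, for the field $\bB_n$.
It is even, by uniqueness, because $\bB_n$ is odd. Its energy is bounded, by
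\eqref{eq:mucap} and \eqref{eq:capmu}.

By \eqref{eq:capmu} and \eqref{eq:log}, and since $\sig\ge1$, the measure of
$v_{j,n}$ has mass at least $\gm^{-1}(\ln j)^{1-N}$. For $j\ge j_o$, with $j_o$
independent of $n$, this exceeds the unit of mass $j^{-b(N-1)/2}$ of $\cQ_j$.
Therefore, by Lemma~\ref{L:mass},
\[
|[v_{j,n}\ge\nu t_j]\cap2\cQ_j|\ge4^{-N}\nu\,|2\cQ_j|.
\]
Pass to a diagonal subsequence along which $v_{j,n}\to v_j$ a.e., for every
$j\ge j_o$. The last inequality persists for $v_j$. By Step~1, the set
\[
\Sigma=\bigcup_{j\ge j_o}\Omega(v_j)
\]
fills at least a fixed fraction of each box $2\cQ_j$. On the other hand, a slab
$\{|x\cdot e|\le d\}$ with $|e|=1$ fills at most the fraction
$\sqrt N\,d\,j^{-b/2}$. We conclude that
\begin{equation}\label{eq:slab}
\Sigma=-\Sigma,\qquad\text{and $\Sigma$ is contained in no slab.}
\end{equation}

\smallskip\noindent\emph{Step 3. Comparison.}
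Let $y\in\Omega$. By Step~1 there is $\tau_y>0$ such that $u_n\ge\tau_y$ in
$y+3\tau_yK$ for large $n$. We claim that
\begin{equation}\label{eq:move}
x+\tau\Sigma\subset\Omega\qquad\text{for all }x\in y+\tau_yK
\text{ and }0<\tau\le\tau_y.
\end{equation}
Fix such $x$ and $\tau$, and fix $j\ge j_o$. Since $\bB_n$ does not depend on
the point, $f_n=\tau v_{j,n}((\,\cdot-x)/\tau)$ solves $\dvg\bB_n(Df_n)=0$ in
$G=x+\tau(3\cQ_j\setminus\overline K)$. For large $n$, the function
$\vp_n=(f_n-u_n)_+$ is dominated by $f_n$ and vanishes in $x+2\tau K$. Hence
$\vp_n\in\Wo(G)$. Using it as a test function for both $f_n$ and $u_n$ gives
\begin{multline*}
\int_G\big[\bB_n(Df_n)-\bB_n(Du_n)\big]\cdot D\vp_n\,dz\\
\le\int_G\big[\bA_n(z,Du_n)-\bB_n(Du_n)\big]\cdot D\vp_n\,dz.
\end{multline*}
The energies of $f_n$ and $u_n$ in $G$ are bounded, so the right-hand side is
$O(1/n)$. By \eqref{eq:um}, $\cE(\vp_n)\to0$. Thus
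$u\ge\tau v_j((\,\cdot-x)/\tau)$ a.e.\ in $x+3\tau\cQ_j$, and \eqref{eq:move}
follows.

\smallskip\noindent\emph{Step 4. Translation invariance.}
The set $X=\{e\in\rn:\Omega+\rr e\subset\Omega\}$ is a linear subspace.
Suppose $X\ne\rn$, and let $\pi$ be the orthogonal projection onto $X^\perp$.
By \eqref{eq:slab} there are $z_k\in\Sigma$ with $|\pi z_k|\to\infty$. We may
assume that $e_k=\pi z_k/|\pi z_k|$ tends to a unit vector $e\in X^\perp$.

Given $y\in\Omega$ and $a\ne0$, apply \eqref{eq:move} for large $k$, with
$x=y+a(e-e_k)$ and $\tau=|a|/|\pi z_k|$. Since $\pm z_k\in\Sigma$,
\[
y+ae+a\,\frac{z_k-\pi z_k}{|\pi z_k|}=x+\frac{a\,z_k}{|\pi z_k|}\in\Omega.
\]
As $z_k-\pi z_k\in X$, this implies $y+ae\in\Omega$. Hence $e\in X$, which is
impossible. So $X=\rn$, and therefore $\Omega=\rn$. \qed

\subsection{Proof under (H2)}\label{S:H2}
Require first that $q\ge2N/(p_1-1)$. Since $\kp<1$ and
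$\kp p_1\le(N-p_1)/(N-1)$, this gives $1-\kp p_N\ge(p_1-1)/(2N)$. The constants
of Section~\ref{S:DG} then depend only on $N$, $\Lambda$ and $p_1$.

Let $k_j=2^{-j}\nu$ for $0\le j\le J$, and suppose that
$k_J^{p_N-p_1}\ge\frac12$. Then $v_j=u/k_j$ is a super-solution for the field
$k_j^{1-p_1}\bA(x,k_j\xi)$, which satisfies \eqref{eq:str} with $2\Lambda$ in
place of $\Lambda$. By \eqref{eq:cacc}, the integral of $|Dv_j|^{p_1}$ over
$2K\cap[v_j<1]$ is at most $\gm$. Put $a_j=|[u<k_j]\cap2K|$. By
\eqref{eq:meas} and the Poincar\'e inequality for $\min\{(1-v_j)_+,\frac12\}$,
\[
\nu\,a_{j+1}\le\gm\int_{2K\cap[\frac12<v_j<1]}|Dv_j|\,dx
\le\gm(a_j-a_{j+1})^{1-\frac1{p_1}}.
\]
Raising to the power $p_1/(p_1-1)$ and summing gives
$a_J\le\gm\nu^{-1}J^{1/p_1-1}$. Fix $J$, depending only on $N$, $\Lambda$ and
$p_1$, so large that Lemma~\ref{L:DG} applies to $v_J$. Then $u\ge k_J/2$ in
$K$. The assumption made on $k_J$ holds if we also require
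$q\ge\log_2(1/k_J)$. \qed

\section{Proof of Theorem~\ref{T:P}}
By \eqref{eq:scale} we may assume $h=R=1$. Set $t_*=2/\eta$, $U=L_ot_*K$ and
$L=2L_ot_*$. Let $f\ge0$ be superharmonic in $U$, with $\inf_Kf\le1$. Then
\begin{equation}\label{eq:massb}
\text{the measure of $f$ gives $t_*K$ mass at most }t_*^{N-1}.
\end{equation}
Indeed, otherwise Proposition~\ref{P:pos} would give $f\ge\eta t_*=2$ in
$t_*K$. In particular $\mu(K)\le t_*^{N-1}$.

For $k\ge1$, let $v$ be the function given by Lemma~\ref{L:red} for
$\min\{u,k\}$ and $S=\overline K$. Its measure is carried by
$\overline K\subset t_*K$, so \eqref{eq:massb} bounds its total mass. By
Lemma~\ref{L:weak},
\[
|[u\ge k]\cap K|\le|[v\ge k]|\le\gm k^{-s}.
\]
The upper bound in \eqref{eq:loc} now follows from Proposition~\ref{P:up}.

Next take the boxes $\cQ_j$ of Lemma~\ref{L:pot}(ii) for $\lm=\mu_o$. They lie
in $t_*K$, so $L_o\cQ_j\subset U$. Proposition~\ref{P:pos}, applied on $\cQ_j$
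to $u-\inf_{L_o\cQ_j}u$, gives
\[
\inf_{\cQ_j}u\ge\inf_{L_o\cQ_j}u+\eta t_j.
\]
Since $L_o\cQ_{j+1}\subset\cQ_j$, adding these inequalities yields
$u(0)\ge\eta\sum_jt_j\ge\gm^{-1}\bW_{\mu_o}(1)$.

For \eqref{eq:glob}, fix $h>0$. The boxes $x+hQ_R$ exhaust $\rn$ as
$R\to\infty$, so \eqref{eq:loc} applies for large $R$. Moreover
$\bW_{\mu_o}(x,R)$ increases to $\bW_\mu(x,\infty)$. Let $R\to\infty$, and then
$h\to0$. \qed

\section{Proof of Theorem~\ref{T:W}}\label{S:W}
Let $F=\rn\setminus E$ and $\lm(S)=\cp(S\cap F\cap K)$. For $\rho\le1\le t$ we
have
\[
\lm(tQ_\rho)\le\gm t^{N-1}\rho^{\sig-1}.
\]
If $tQ_\rho\subset K$, this follows from \eqref{eq:box}. Otherwise
$t\rho^\kp\ge t\rho^{1/p_N}>1$, and it follows from the boundedness of $\lm$.
Therefore $w_{\lm/\gm}\le\delta\le w_\lm$ in $(0,1]$. By
Lemma~\ref{L:pot}(i), for any $c,R>0$,
\begin{equation}\label{eq:equiv}
\text{\eqref{eq:W} holds}\quad\Longleftrightarrow\quad\bW_{c\lm}(R)=\infty.
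\end{equation}

\subsection{Necessity}\label{S:nec}
Assume that \eqref{eq:W} fails. Fix an open cube
$U\supset\overline E\cup2\overline K$. For $n\ge2$ let $v_n$ be the potential
of $S_n=F\cap\overline Q_{1/n}$ in $U$ of height $1$, and let $\mu_n$ be its
measure. By \eqref{eq:mucap}, \eqref{eq:point} and \eqref{eq:capmu},
\[
\mu_n\le\gm\lm,\qquad\mu_n(U)\to0,\qquad\cE(v_n)\to0.
\]
Hence $w_{\mu_n}\le w_{\gm\lm}$, and $w_{\mu_n}\to0$ pointwise. By
\eqref{eq:equiv} and dominated convergence, $\bW_{\mu_n}(1)\to0$. Also
$\int v_n^s\,dx\to0$, since $0\le v_n\le1$.

Thus, for any fixed $h\in(0,1)$ and for large $n$, the function $v_n(hy)/h$
satisfies the hypotheses of Proposition~\ref{P:up} with $M=1$. This gives
\[
v_n(0)\le\gm\big[h+\bW_{\mu_n}(1)\big].
\]
Choose first $h$ and then $n$, so that $v_n(0)<\frac12$. Since $v_n=1$ a.e.\ on
$S_n$, the lower limit of $v_n$ at the origin, taken within $E$, is less than
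$\frac12$.

Take $g\in C_o^\infty(Q_{1/n})$ with $0\le g\le1$ and $g(0)=1$, and let $u$
solve \eqref{eq:D}. Approximate $u$ by $u^j\in g+C_o^\infty(E)$, and $v_n$ by
$v^j\in\z+C_o^\infty(U\setminus S_n)$, with $\z$ as in Lemma~\ref{L:red}. The
Lipschitz functions $(u^j-(v^j)_+)_+$ vanish on $F$, because $v^j=1$ on $S_n$
and $g=0$ on $F\setminus S_n$. Hence $(u-v_n)_+\in\Wo(E)$, and $u\le v_n$ in
$E$ by comparison. So $u$ does not tend to $g(0)$, and the origin is not
regular.

\subsection{Sufficiency}
Assume \eqref{eq:W}, and either (H1) near the origin or (H2). Let $u$ solve
\eqref{eq:D}, and extend it by $g$ outside $E$. By comparison with constants,
$u$ is bounded in $E$. It suffices to show that the upper limit of $u$ at the
origin is at most $g(0)$, since the same argument then applies to $-u$.

Suppose that this upper limit exceeds $k+h$, where $k>g(0)$ and $h\in(0,1]$.
Let $O\subset K$ be a neighborhood of the origin in which $g<k$ and (H1) or
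(H2) holds. In $O$ the function $z=(u-k)_+$ satisfies $z\le|u-g|$. So for
$0\le\vp\in C_o^\infty(O)$ we may test \eqref{eq:D} with $\vp\min\{1,z/\eps\}$.
Letting $\eps\to0$ shows that $z$ is a sub-solution in $O$. Equivalently, $-z$
is a super-solution in $O$ for the field $\check\bA(x,\xi)=-\bA(x,-\xi)$.

Let $c=\Lambda^{-1}h^{p_N-1}$. Take the boxes $\cQ_j=t_jQ_{\rho_j}$ of
Lemma~\ref{L:pot}(ii) for $c\lm$, with $R$ so small that all the boxes
$U_j=L_o\cQ_j$ lie in $O$. By \eqref{eq:equiv}, $\sum_jt_j=\infty$. Choose
compact sets $S_j\subset F\cap\cQ_j$ with
$c\cp S_j>t_j^{N-1}\rho_j^{\sig-1}$. Let $v_j$ be the potential of $S_j$ in
$U_j$, of height $h$, for the field $\check\bA$. By \eqref{eq:capmu} its
measure satisfies
\[
\mu_j(\cQ_j)\ge c\cp(S_j;U_j)\ge c\cp S_j>t_j^{N-1}\rho_j^{\sig-1}.
\]
Hence $v_j\ge\eta t_j$ in $\cQ_j$, by Proposition~\ref{P:pos}.

Let $M_j=\sup_{U_j}z$. Since $v_j\le h\le M_j$, in $U_j$ we have
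\[
\big(v_j-(M_j-z)\big)_+\le\min\{v_j,|u-g|\}\in\Wo(U_j\cap E)
\subset\Wo(U_j\setminus S_j).
\]
By comparison, $v_j\le M_j-z$ in $U_j$. As $U_{j+1}\subset\cQ_j$, it follows
that $M_{j+1}\le M_j-\eta t_j$ for all $j$. This contradicts
$\sum_jt_j=\infty$. \qed

\section{Explicit Conditions for Regularity}\label{S:ex}
\subsection{Comparison with the Classical Wiener Integral}
Continue to write $F=\rn\setminus E$, and set
\[
\Theta(\rho)=\frac{\cp(F\cap Q_\rho)}{\rho^{\sig-1}},\qquad
\beta(p)=\frac1{(N-1)(1-\kp p)}\quad\text{for }p_1\le p\le p_N.
\]

\begin{proposition}\label{P:cl}
Under \eqref{eq:range},
\[
\int_0^1\Theta^{\beta(p_N)}\frac{d\rho}\rho=\infty
\quad\Longrightarrow\quad\eqref{eq:W}\quad\Longrightarrow\quad
\int_0^1\Theta^{\beta(p_1)}\frac{d\rho}\rho=\infty.
\]
\end{proposition}
\begin{proof}
Denote by $|\cdot|_*$ the measure $d\rho/\rho$ on $(0,1]$. For $t\le1$,
\begin{equation}\label{eq:incl}
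Q_{t^{p_N}\rho}\subset tQ_\rho\subset Q_{t^{p_1}\rho},\qquad
t^{N-1}\rho^{\sig-1}=t^{1/\beta(p)}(t^p\rho)^{\sig-1}.
\end{equation}
If $\Theta(t^{p_N}\rho)^{\beta(p_N)}>t$, then $\delta(\rho)\ge t$. Hence
\[
|[\Theta^{\beta(p_N)}>t]|_*\le|[\delta\ge t]|_*+p_N\ln\frac1t.
\]
Integrate over $t\in(0,1)$. Since $\Theta$ is bounded, the first implication
follows.

If $2^{-j-1}<\delta(\rho)\le2^{-j}$, then \eqref{eq:incl} gives
$\Theta(2^{-jp_1}\rho)^{\beta(p_1)}>\gm^{-1}2^{-j}$. Therefore
\[
\int_0^1\delta\,\frac{d\rho}\rho
\le\sum_{j\ge0}2^{-j}\big|[\Theta^{\beta(p_1)}>\gm^{-1}2^{-j}]\big|_*
\le\gm\int_0^1\Theta^{\beta(p_1)}\frac{d\rho}\rho.\qedhere
\]
\end{proof}

\begin{remark}
If all $p_i=p$, then $\beta(p)=1/(p-1)$, and \eqref{eq:W} is the condition of
\cite{Ma,KM2}. If $\bp=N$, both exponents equal $1/(N-1)$. In all other cases
they differ, and the position of $F$ enters. If $F$ lies in
$\{|x_i|^{p_i}\le|x_N|^{p_N}\text{ for all }i\}$, then
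$F\cap tQ_\rho=F\cap Q_{t^p\rho}$ for $t,\rho\le1$, with $p=p_N$. If $F$ lies
in $\{|x_i|\le|x_1|\text{ for all }i\}$, the same holds with $p=p_1$. In either
case both halves of the proof apply with that $p$, and the exact criterion is
$\int_0^1\Theta^{\beta(p)}d\rho/\rho=\infty$.
\end{remark}

\subsection{Proof of Corollary~\ref{C:cone}}
Here the constants may depend on $E$, and $\rho$ is small.

(i) There is $\theta>0$ such that, for small $\ell$, the set $F\cap\ell K$
contains a closed cube $S_\ell$ of edge $\theta\ell$, with edges parallel to
the axes. If $t\le1$ and $\ell=t\rho^{1/p_1}$, then
$S_\ell\subset F\cap tQ_\rho$.

Take first $t=1$. If $\sig=1$, then \eqref{eq:log} gives
$\Theta(\rho)\ge\gm^{-1}|\ln\rho|^{1-N}$. If $\sig>1$ and $I$ is empty, then
\eqref{eq:Tr} gives $\Theta(\rho)\ge\gm^{-1}$. In both cases \eqref{eq:W}
follows from Proposition~\ref{P:cl}.

Now let $\sig>1$, and let $I$ have $n\ge1$ elements. Suppose that $t\le1$ and
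$\cp(F\cap tQ_\rho)\le t^{N-1}\rho^{\sig-1}$. Then there is
$\vp\in C_o^\infty(2K)$, equal to $1$ on $S_\ell$, with
$\cE(\vp)\le2t^{N-1}\rho^{\sig-1}$. By \eqref{eq:Tr}, and since $\sig<N$,
$|[\vp\ge\frac12]|\le\gm t^N\rho^\sig$.

The projection of $S_\ell$ onto the variables $x_i$, $i\notin I$, has measure
$(\theta t)^{N-n}\rho^{\sig-\sig_I}$. By Chebyshev's inequality, we can freeze
these variables so that the resulting function $f$ on $\rr^n$ satisfies
\[
\cE(f)\le\gm t^{n-1}\rho^{\sig_I-1},\qquad
|[f\ge\tfrac12]|\le\gm t^n\rho^{\sig_I},\qquad
|[f\ge1]|\ge(\theta t)^n\rho^{n/p_1}.
\]
Here $\cE$ is formed with the exponents $p_i$, $i\in I$. Apply \eqref{eq:log}
in $\rr^n$, with $J$ of the order of $|\ln\rho|$. Since $\sig_I\le1$,
\[
\big(t^{n-1}\rho^{\sig_I-1}\big)^{\sig_I}\ge
\gm^{-1}|\ln\rho|^{\sig_I-n}\big(t^n\rho^{\sig_I}\big)^{\sig_I-1}.
\]
The powers of $\rho$ cancel, and since $\sig_I<n$ we get
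$t\ge\gm^{-1}|\ln\rho|^{-1}$. All smaller $t$ thus satisfy the inequality in
\eqref{eq:delta}. Hence $\delta(\rho)\ge\gm^{-1}|\ln\rho|^{-1}$, and
\eqref{eq:W} holds.

(ii) Choose $\eps>0$ with $(1+\eps)ap_1\le p_i$ for all $i\in I$. The set
$F\cap Q_\rho$ lies in a box with half-edges $\rho^{1/p_1}$ for $i\notin I$,
and $\gm\rho^{(1+\eps)/p_i}$ for $i\in I$. By \eqref{eq:box},
$\Theta(\rho)\le\gm\rho^{\eps(\sig_I-1)}$. So \eqref{eq:W} fails by
Proposition~\ref{P:cl}, and Theorem~\ref{T:W} applies. \qed

\section{Proof of Theorem~\ref{T:S}}
The set $E$ will be a cylinder over a lower-dimensional set with an irregular
point. The function $\delta$ is lower semicontinuous for any exponents, so
\eqref{eq:W} is still meaningful.

For $2\le j\le N$ put $\sig_j=\sum_{i\le j}1/p_i$ and
$\kp_j=(\sig_j-1)/(j-1)$. Always $\kp_2<1/p_2$, while $\kp_N>1/p_N$ by
assumption. Let $n<N$ be the largest index with $\kp_n<1/p_n$. For $j>n$, the
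identity $(j-1)\kp_j=(j-2)\kp_{j-1}+1/p_j$ gives $\kp_{j-1}\ge\kp_j$. Hence
\[
\frac1{p_N}<\kp_n<\frac1{p_n},
\]
and $p_1,\dots,p_n$ satisfy \eqref{eq:range} in $\rr^n$. Set
\[
\hat\sig=\sig_n+\frac1{p_N},\qquad\hat\kp=\frac{\hat\sig-1}n,\qquad
d=\frac1{\hat\kp}-p_1.
\]
Then $0<\hat\kp<\kp_n$, and so $d>1/\kp_n-p_1>0$.

Primes will denote objects in $\rr^n$. For a large $j_o$ and $j\ge j_o$, let
\[
r_j=2^{-j}j^{-d},\qquad S_j=(2^{-j/p_1},0,\dots,0)+\overline{Q'_{r_j}},
\]
and define
\[
E'=K'\setminus\Big(\{0\}\cup\bigcup_{j\ge j_o}S_j\Big),\qquad
E=E'\times(-1,1)^{N-n}.
\]

\subsection{The Origin Is Not Regular}
For $2^{-j-1}<\rho\le2^{-j}$, the box $Q'_\rho$ meets only the $S_i$ with
$i\ge j$. By \eqref{eq:box}, \eqref{eq:point} and the finite subadditivity of
capacity, $\Theta'(\rho)\le\gm j^{-d(\sig_n-1)}$. Thus
\[
\Theta'(\rho)^{\beta'(p_1)}\le\gm j^{-d/(1/\kp_n-p_1)},
\]
which is summable in $j$. By Proposition~\ref{P:cl}, the Wiener condition fails
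for $E'$. By Section~\ref{S:nec}, there is $g'\in C_o^\infty(\rr^n)$, with
$0\le g'\le1$ and $g'(0)=1$, such that the corresponding solution $u'\ge0$ of
the $n$-dimensional equation \eqref{eq:proto} in $E'$ has lower limit less than
$\frac12$ at the origin.

Regarded as a function of $N$ variables, $u'$ solves \eqref{eq:proto} in $E$.
Take $\psi\in C_o^\infty((-1,1)^{N-n})$ with $0\le\psi\le1=\psi(0)$. Let $u$ be
the solution in $E$ with datum $g=g'(x_1,\dots,x_n)\psi(x_{n+1},\dots,x_N)$.
Approximate $u$ by $u^j\in g+C_o^\infty(E)$, and $u'$ by
$v^j\in g'+C_o^\infty(E')$. The functions $(u^j-(v^j)_+)_+$ vanish outside
$E$. Hence $(u-u')_+\in\Wo(E)$, and $u\le u'$. So the origin is not regular
for $E$.

\subsection{The Wiener Condition Holds}
Let $f$ be a test function of the $n+1$ variables $x_1,\dots,x_n,x_N$, equal to
$1$ on $S_j\times\{0\}$. We claim that its energy is at least
$c_or_j^{\hat\sig-1}$, with $c_o>0$ depending only on the exponents. By
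translation and scaling, we may replace $S_j$ by $\overline{K'}$ and $r_j$ by
$1$. If $\int|f_{x_N}|^{p_N}$ is small, then $f\ge\frac12$ on half of
$K'\times(-1,1)$, and the claim follows from \eqref{eq:Tr} in $\rr^{n+1}$.

Suppose that $S_j\subset tQ'_\rho$. Integrate this bound over
$|x_i|\le\frac12t\rho^{1/p_i}$, $n<i<N$, to get
\[
\cp(tQ_\rho\setminus E)\ge c_or_j^{\hat\sig-1}t^{N-n-1}\rho^{\sig-\hat\sig}.
\]
Consequently, for $t,\rho\le1$, we have $\delta(\rho)\ge t$ provided that
\begin{equation}\label{eq:adm}
S_j\subset tQ'_\rho\qquad\text{and}\qquad t<c_o^{1/n}(r_j/\rho)^{\hat\kp}.
\end{equation}
For a small $c>0$, take
\[
t=\frac cj,\qquad\rho_j=2^{-j}\Big(\frac{2j}c\Big)^{p_1},\qquad
\rho_j\le\rho\le2\rho_j.
\]
Then $t\rho^{1/p_1}\ge2\cdot2^{-j/p_1}$, and $r_j/\rho$ is comparable to
$c^{p_1}j^{-1/\hat\kp}$. Since $\hat\kp p_1<1$, we can fix $c$ so that the
second condition in \eqref{eq:adm} holds for all $j$. Since $\hat\kp p_i<1$ for
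$i\le n$, the first condition holds for large $j$.

Thus $\delta\ge c/j$ on $[\rho_j,2\rho_j]$ for large $j$. As
$\rho_j\le2\rho_{j+1}$, these intervals cover all small $\rho>0$. Hence
$\delta(\rho)\ge\gm^{-1}|\ln\rho|^{-1}$ for small $\rho$, and \eqref{eq:W}
holds. \qed

\end{document}
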